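# Carleson perturbations of elliptic operators in arbitrary open sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Akman, Hofmann, Martell and Toro proved the Fefferman–Kenig–Pipher perturbation theorem in 1-sided NTA domains satisfying the capacity density condition. We prove it in every proper open subset of $\mathbb R^d$, $d\ge3$, with constants depending only on dimension and ellipticity. We replace the difference of the coefficients by a smaller quantity, the local distance between the two spaces of solutions, and we find the optimal dependence of the reverse Hölder exponent on the size of the perturbation. As a consequence, solvability of the Dirichlet problem in some $L^p$ is stable under large Carleson perturbations in open sets with Ahlfors regular boundary, with no connectivity assumption.

## 1. Introduction

Let $d\ge3$, let $\Omega\subsetneq\mathbb R^d$ be open, and put $\delta(Y)=\operatorname{dist}(Y,\partial\Omega)$. For $i=0,1$ let $L_i=-\operatorname{div}A_i\nabla$. The matrices are real, measurable, not necessarily symmetric, and satisfy $A_i\xi\cdot\xi\ge\Lambda^{-1}|\xi|^2$ and $|A_i|\le\Lambda$.

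We write $G_i$ for the Green function and the Green operator, and $\omega_i^X$ for the elliptic measure. If $\Omega$ is unbounded, $\omega_i^X$ may charge $\infty$, so it is always a probability measure. The mean of $u$ over $E$ is $\langle u\rangle_E$. The classical discrepancy is
$$\varrho(Y)=\|A_1-A_0\|_{L^\infty(B(Y,\delta(Y)/2))}.$$

### 1.1. Previous results

After [FJK, D, F], Fefferman, Kenig and Pipher [FKP] proved in Lipschitz domains that the $A_\infty$ property of elliptic measure is preserved when $\varrho^2\delta^{-1}dY$ is a Carleson measure. This was extended to chord-arc domains in [MPT] and to 1-sided chord-arc domains in [CHM, CHMT].

Akman, Hofmann, Martell and Toro [AHMT] removed surface measure from the statement. They assume interior corkscrews, Harnack chains and the capacity density condition (CDC). Their norm is
$$|||\varrho|||=\sup_{B,B'}\frac1{\omega_0^{X_B}(B')}\int_{B'\cap\Omega}\varrho(Y)^2\,\frac{G_0(X_B,Y)}{\delta(Y)^2}\,dY .$$
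Here $B$ is a ball centred on $\partial\Omega$ of radius $r<\operatorname{diam}\partial\Omega$, with corkscrew point $X_B$. The ball $B'$ is centred in $2B\cap\partial\Omega$ and has radius less than $c_0r/4$, where $c_0$ is the corkscrew constant. They prove that $|||\varrho|||<\infty$ implies $\omega_1\in RH_q(\omega_0)$ for some $q>1$, and that any given $q$ is reached when the norm is small. The dependence of $q$ on the norm is not made explicit.

The strongest later results known to me are these.

* Cao, Domínguez, Martell and Tradacete [CDMT] characterize $\omega_1\in A_\infty(\omega_0)$ in the same domains.
* Feneuil and Poggi [FP] allow scalar-multiplicative and antisymmetric perturbations. They still need corkscrews, Harnack chains and doubling elliptic measures. They also treat degenerate operators, which we do not.
* Feneuil [Fe] allows $L^2$ averages of $A_1-A_0$ in 1-sided chord-arc domains when one matrix is locally Lipschitz.
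* Cao, Hidalgo-Palencia and Martell [CHPM] drop Harnack chains, keeping corkscrews and assuming Ahlfors regularity. They transfer a corona decomposition, which does not imply absolute continuity.
* David, Gloria, Mayboroda and Qi [DGMQ] show in the half-space that closeness in the sense of homogenization can replace pointwise closeness. They need the relative period to decay like a power of $\delta$.

### 1.2. New results

Let $\mathcal W$ be the family of maximal dyadic cubes $I$ with $100\operatorname{diam}I\le\operatorname{dist}(I,\Omega^c)$. Write $\ell(I)$ for the side, $x_I$ for the centre, and $tI$ for the open concentric dilate.

**Definition.** Let $\alpha(I)$ be the least $a\ge0$ with the following property. For $\{i,j\}=\{0,1\}$ and every bounded solution of $L_iu=0$ in $8I$, there is a solution of $L_jh=0$ in $4I$ with
$$\langle|u-h|\rangle_{4I}\le a\operatorname*{osc}_{8I}u .$$
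The least value exists by interior estimates and Fatou's lemma. Constant $h$ shows that $\alpha(I)\le1$. Put
$$V=\sum_{I\in\mathcal W}\frac{\alpha(I)^2}{\ell(I)^2}\mathbf 1_I,\qquad M_i=\sup_{X\in\Omega}G_iV(X).$$

Proposition 5.1 gives $\alpha(I)\le C\inf_I\varrho$, so
$$M_0\le C\sup_{X\in\Omega}\int_\Omega\varrho(Y)^2\,\frac{G_0(X,Y)}{\delta(Y)^2}\,dY .$$
It also bounds $\alpha$ by the local quantities used in [FP] and [Fe], and by a power of the relative period in [DGMQ].

**Theorem 1.1.** There is $C=C(d,\Lambda)$ such that the following hold in every open set $\Omega\subsetneq\mathbb R^d$.

**(a)** If $G_0V(X)<\infty$, then $\omega_0^X\ll\omega_1^X$ and
$$\int\log\frac{d\omega_0^X}{d\omega_1^X}\,d\omega_0^X\le C\,(1+G_0V(X)).$$

Suppose now that $M_0\le M$, where $0<M<\infty$.

**(b)** $M_1\le CMe^{CM}$.

**(c)** For every $X\in\Omega$ the measures $\omega_0^X$ and $\omega_1^X$ are mutually absolutely continuous, and
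$$\Big\|\frac{d\omega_1^X}{d\omega_0^X}\Big\|_{L^q(\omega_0^X)}\le C\qquad\text{for }\ q=1+\frac{e^{-CM}}{C\sqrt M},\tag{1.1}$$
$$\Big\|\frac{d\omega_0^X}{d\omega_1^X}\Big\|_{L^s(\omega_1^X)}\le C\qquad\text{if }\ s>1\text{ and }s(s-1)M\le1/C.\tag{1.2}$$

In the domains of [AHMT], a bound (1.1) that is uniform in $X$ gives $RH_q$ by a change of pole. Section 6.3 shows that Theorem 1.1 contains both parts of their main theorem.

The exponent in (1.1) has the right form for both small and large $M$.

**Theorem 1.2.** Let $\Omega$ be a half-space and $A_0=\mathrm{Id}$. There are $\Lambda$ and $C$ such that for every $M>0$ there is a symmetric $A_1$ with $M_0\le M$ and
$$\frac{d\omega_1^X}{d\omega_0^X}\notin L^q(\omega_0^X)\qquad\text{for }\ q=1+\frac{Ce^{-M/C}}{\sqrt M}.$$

In the next two corollaries we assume that $\Omega$ is bounded or $\partial\Omega$ is unbounded. Neither corollary assumes corkscrews or any connectivity.

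Suppose $\partial\Omega$ is $(d-1)$-Ahlfors regular, with surface measure $\sigma$. Let $Nu(x)=\sup\{|u(Y)|:Y\in\Omega,\ |Y-x|<2\delta(Y)\}$. We say that $L_i$ satisfies $(D_p)$ if $\|Nu\|_{L^p(\sigma)}\le C\|f\|_{L^p(\sigma)}$ whenever $u(X)=\int f\,d\omega_i^X$ and $f\in C_c(\partial\Omega)$. Put
$$\|\alpha\|_{\mathcal C}=\sup_{x\in\partial\Omega,\ R>0}R^{1-d}\sum_{I\subset B(x,R)}\alpha(I)^2\ell(I)^{d-1}.$$
This is at most a constant times the Carleson norm of $\varrho^2\delta^{-1}dY$.

**Corollary 1.3.** Suppose that $\partial\Omega$ is Ahlfors regular, that $L_0$ satisfies $(D_p)$ with $1<p<\infty$, and that $\|\alpha\|_{\mathcal C}\le m$ with $0<m<\infty$. Then $M_0\le C'm$, and $L_1$ satisfies $(D_r)$ for
$$r=p\,\big(1+C'\sqrt m\,e^{C'm}\big).$$
Here $C'$ depends on $d,\Lambda,p$ and the Ahlfors regularity and $(D_p)$ constants.

If $\Omega$ also has corkscrews, $(D_p)$ for some $p$ is equivalent to the weak-$A_\infty$ property (see [HL, AHMMT]). So that property is stable under large Carleson perturbations. Since $\alpha$ is symmetric in the two operators, the characterization in [AHMMT] extends to every Carleson perturbation $L$ of the Laplacian: $L$ satisfies some $(D_p)$ if and only if $\partial\Omega$ is uniformly rectifiable and $\Omega$ satisfies the weak local John condition.

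Let $\Delta_I=\partial\Omega\cap B(x_I,5\delta(x_I))$.

**Corollary 1.4.** If $\Omega$ satisfies the CDC, then
$$M_0\le C'\sup_{\partial\Omega}\sum_I\alpha(I)^2\mathbf 1_{\Delta_I}\le C''\sum_{k\in\mathbb Z}\ \sup_{\ell(I)=2^k}\alpha(I)^2,$$
with constants depending on $d,\Lambda$ and the CDC constant.

So a square-Dini condition suffices in every such set. In the setting of [DGMQ], this and Proposition 5.1(iv) show that a relative period $\varepsilon\lesssim(\log(2/\ell))^{-1/\beta}$ at scale $\ell\le1$ is enough. There, $\varepsilon\lesssim\ell^{a}$ with $a\ge1$ is required.

### 1.3. The idea

Let $v>0$ solve $L_1v=0$ and let $g=G_0(X,\cdot)$. Formally, Moser's test function $g/v$ gives
$$\log v(X)-\int\log v\,d\omega_0^X=\int g\,A_1\nabla\log v\cdot\nabla\log v+\int(A_0-A_1)\nabla\log v\cdot\nabla g\ \ge\ -C\int|A_1-A_0|^2\frac{|\nabla g|^2}{g}.$$
Away from the pole, interior estimates alone bound the last integral by $\int\varrho^2\delta^{-2}g$. Section 3 proves a rigorous version, with $\alpha$ in place of $\varrho$ and with powers as well as the logarithm.

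The statement of Theorem 1.1 is modelled on Girsanov's entropy formula and Kazamaki's theorem on BMO martingales [Kaz]. The proofs use no stochastic calculus.

## 2. Preliminaries

In Sections 2–5, constants depend only on $d$ and $\Lambda$ unless stated otherwise. Write $I\sim J$ if $10I\cap10J\ne\emptyset$. Then $\ell(I)\approx\ell(J)$, and each $I$ has boundedly many such neighbours.

**The energy space.** Let $\mathcal D\subset L^{2d/(d-2)}(\Omega)$ be the completion of $C_c^\infty(\Omega)$ in the norm $\|\nabla\cdot\|_2$. We use two standard facts.

* **(D1)** Let $u,u':\Omega\to\mathbb R^k$ have gradients in $L^2$ and take values in a compact set near which $\Theta$ is smooth. If $u-u'\in\mathcal D^k$, then $\Theta(u)-\Theta(u')\in\mathcal D$.
* **(D2)** Every $0\le\varphi\in\mathcal D$ is the limit, in $\mathcal D$ and a.e., of compactly supported functions $\varphi_n$ with $0\le\varphi_n\le\varphi$.

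**Elliptic measure.** For $f\in\mathcal F:=\mathbb R+C_c^\infty(\mathbb R^d)$, let $H_if$ be the $L_i$-solution with $H_if-f\in\mathcal D$. By the maximum principle, $H_if(X)=\int f\,d\omega_i^X$ for a unique probability measure $\omega_i^X$ on the boundary of $\Omega$ in $\mathbb R^d\cup\{\infty\}$. Its restriction to $\partial\Omega$ is the usual elliptic measure.

Let $\mathcal F_+$ consist of the everywhere positive members of $\mathcal F$. They approximate uniformly every nonnegative continuous function on this compact boundary.

**Green function.** By [GW, HK], $0\le G_i(X,Y)\lesssim|X-Y|^{2-d}$, and the reverse bound holds for $|X-Y|\le\delta(X)/2$. Hence
$$G_i\mathbf 1_I\lesssim\ell(I)^2\ \text{ in }\Omega,\qquad G_i\mathbf 1_I\gtrsim\ell(I)^2\ \text{ in }I.\tag{2.1}$$
If $\phi$ is bounded with compact support in $\Omega$, then $G_i\phi$ is the solution in $\mathcal D$ of $L_iu=\phi$. It is bounded and continuous. The same holds for the adjoint operators.

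**Interior estimates.** We use the De Giorgi–Nash–Moser estimates freely [GT, Ch. 8]. In particular, let $L$ be $L_1$ or $L_0^\top$, and suppose $u\ge0$ and $|Lu|\lesssim\delta^{-2}u$. With $u_I=u(x_I)$, the Harnack and Caccioppoli inequalities give
$$u\approx u_I\ \text{ on }10I,\qquad \ell(I)^2\langle|\nabla u|^2\rangle_{10I}\lesssim u_I^2.\tag{2.2}$$

**Majorants.** In Sections 2–4 we allow, more generally,
$$V=\sum_Ia_I^2\,\ell(I)^{-2}\mathbf 1_I,\qquad \alpha(I)\le a_I\le1,$$
and define $M_i$ with this $V$. Enumerate $\mathcal W$ and let $V_n$ be the sum of the first $n$ terms. By (2.1),
$$a_I^2\le C_1M_0.\tag{2.3}$$

**Lemma 2.1.** There is $c_1>0$ with the following property. Fix $I_0\in\mathcal W$ and put $\chi=\mathbf 1_{I_0}/|I_0|$. Suppose that $\kappa=0$, or that $\kappa>0$ and $\kappa M_0\le c_1$. Let $g,g_0\in\mathcal D$ solve
$$L_0^\top g+\kappa V_ng=\chi,\qquad L_0^\top g_0=\chi .$$
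Then $0\le g\le g_0\in L^\infty$, the function $g$ satisfies (2.2), and
$$\int Vg_0=\langle G_0V\rangle_{I_0}.\tag{2.4}$$

*Proof.* The bounds $0\le g\le g_0\in L^\infty$ follow from the maximum principle and (2.1). Testing the equation of $g_0$ with $G_0V_n$ and letting $n\to\infty$ gives (2.4).

Let $\ell=\ell(I_0)$ and test the equation of $g$ with $G_0\chi$. By (2.1) and (2.4),
$$\langle g\rangle_{I_0}=\langle G_0\chi\rangle_{I_0}-\kappa\int V_n\,g\,G_0\chi\ge(c-Cc_1)\ell^{2-d}\gtrsim\ell^{2-d}$$
if $c_1$ is small. By (2.3), $\kappa V_n\lesssim\delta^{-2}$. The weak Harnack inequality therefore gives $g\gtrsim\ell^{2-d}$ on $I_0$, that is, $\chi\lesssim\delta^{-2}g$. So $|L_0^\top g|\lesssim\delta^{-2}g$ in all of $\Omega$. ∎

## 3. The main inequality

**Proposition 3.1.** Let $v$ satisfy $\nabla v\in L^2(\Omega)$ and $0<\inf v\le\sup v<\infty$. Suppose $L_1v=\phi$, where $\phi$ has compact support in $\Omega$ and $|\phi|\le Vv$. Then there is $\tilde v\approx v$ with $\tilde v-v\in\mathcal D$ such that
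$$\int\tilde v^{\,p-1}A_0\nabla\tilde v\cdot\nabla g\ \ge\ -\frac{C_2}{1-p}\int V\tilde v^{\,p}g\tag{3.1}$$
for all $0\le p<1$ and all $g$ as in Lemma 2.1 with $\int Vg<\infty$. The constants depend only on $d$ and $\Lambda$.

*Proof.* The function $v$ satisfies (2.2). Put
$$o_I=\frac{\operatorname{osc}_{8I}v}{v_I},\qquad a_I^*=\max_{J\sim I}a_J,\qquad e_I=a_Io_I+(a_I^*)^2,\qquad e_I^*=\sum_{J\sim I}e_J .$$
Then $o_I\lesssim1$ and $e_I\lesssim a_I^*$.

**Step 1: local approximation.** On $10I$ write $v=v'+v''$, where $v''\in W_0^{1,2}(10I)$ solves $L_1v''=\phi$. Then $L_1v'=0$ and $|v''|\lesssim(a_I^*)^2v_I$. Local boundedness for $v'-c$ gives
$$o_Iv_I\lesssim\inf_{c\in\mathbb R}\langle|v-c|\rangle_{10I}+(a_I^*)^2v_I.\tag{3.2}$$

We claim that there is an $L_0$-solution $h_I$ in $4I$ with
$$\langle|v-h_I|\rangle_{4I}\lesssim e_Iv_I,\qquad h_I\approx v_I\ \text{ on }3I.\tag{3.3}$$

Let $\epsilon_0$ be a small constant. If $a_I^*\le\epsilon_0$, apply the definition of $\alpha(I)$ to $v'$. The resulting $h_I$ satisfies the first estimate. The functions $(h_I-\sup_{4I}v)^+$ and $(\inf_{4I}v-h_I)^+$ are $L_0$-subsolutions dominated by $|v-h_I|$. They are therefore at most $C\epsilon_0v_I$ on $3I$. Fixing $\epsilon_0$ small gives the second estimate.

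If $a_I^*>\epsilon_0$, take $h_I\equiv v_I$. Then (3.3) holds because $e_I\ge\epsilon_0^2$.

**Step 2: gluing.** Take a partition of unity $0\le\psi_I\in C_c^\infty(2I)$ with $|\nabla\psi_I|\lesssim1/\ell(I)$, and set
$$\tilde v=\sum_I\psi_Ih_I .$$
By (3.3), $\tilde v\approx v$ and $\langle|\tilde v-v|\rangle_{10I}\lesssim e_I^*v_I$. So (3.2) and Poincaré's inequality give
$$o_I^2\lesssim v_I^{-2}\ell(I)^2\langle|\nabla\tilde v|^2\rangle_{10I}+(e_I^*)^2.\tag{3.4}$$

For all but finitely many $I$ we have $\phi=0$ on $10I$. For these cubes, $\langle|v-h_I|\rangle_{4I}\le\operatorname{osc}_{8I}v$ in both cases of Step 1. Interior estimates for $h_I-v_I$ and $v-v_I$ then give
$$\int_{2I}\Big(|\nabla(h_I-v)|^2+\frac{|h_I-v|^2}{\ell(I)^2}\Big)\lesssim\ell(I)^{d-2}\Big(\operatorname*{osc}_{8I}v\Big)^2\lesssim\int_{10I}|\nabla v|^2.\tag{3.5}$$
By bounded overlap, the series $\tilde v-v=\sum\psi_I(h_I-v)$ converges in $\mathcal D$.

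**Step 3: the equation for $\tilde v$.** Put
$$\mathbf S=\sum_Jh_JA_0\nabla\psi_J,\qquad S=-\sum_JA_0\nabla h_J\cdot\nabla\psi_J .$$
Testing $L_0h_J=0$ with $\psi_J\varphi$ shows that, for compactly supported $\varphi\in W^{1,2}$,
$$\int A_0\nabla\tilde v\cdot\nabla\varphi=\int\mathbf S\cdot\nabla\varphi+\int S\varphi.\tag{3.6}$$

Since $\sum_J\nabla\psi_J=0$, on $I$ we may replace $h_J$ by $h_J-h_I$ in both sums. If $2J$ meets $I$, this difference is an $L_0$-solution in $4I\cap4J$. That set contains the $c\,\ell(I)$-neighbourhood of $I\cap2J$, and by (3.3) the $L^1$ norm of the difference there is $\lesssim e_I^*v_I|I|$. Local boundedness and Caccioppoli's inequality give
$$\ell(I)\|\mathbf S\|_{L^\infty(I)}+\ell(I)^2\langle|S|\rangle_I\lesssim e_I^*v_I.\tag{3.7}$$
Also, $\mathbf S=\sum(h_J-v)A_0\nabla\psi_J$ belongs to $L^2(\Omega)$ by (3.5).

**Step 4: summation.** Put $m_I=\ell(I)^{d-2}g_Iv_I^p$. By (2.2), $m_I\approx m_J$ when $I\sim J$. Let
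$$\mathcal A=\int V\tilde v^{\,p}g\approx\sum_Im_Ia_I^2,\qquad \mathcal Q=\int g\,\tilde v^{\,p-2}|\nabla\tilde v|^2 .$$
Both are finite. From $e_I\lesssim a_I^*$ we get $\sum m_I(e_I^*)^2\lesssim\mathcal A$. Then (3.4) gives $\sum m_Io_I^2\lesssim\mathcal Q+\mathcal A$. By Cauchy–Schwarz,
$$\sum_Im_Ie_I^*\lesssim\sum_Im_Ia_Io_I+\mathcal A\lesssim\sqrt{\mathcal A\mathcal Q}+\mathcal A .$$

Let $\varphi=g\tilde v^{\,p-1}$, which lies in $\mathcal D$ by (D1). By (3.7), and by (2.2) for $g$,
$$\begin{aligned}\int\big(|\mathbf S||\nabla\varphi|+|S|\varphi\big)&\le\int\tilde v^{\,p-1}\big(|\mathbf S||\nabla g|+|S|g\big)+\int g\,\tilde v^{\,p-2}|\mathbf S||\nabla\tilde v|\\&\lesssim\sum_Im_Ie_I^*+\sqrt{\mathcal Q}\,\Big(\sum_Im_I(e_I^*)^2\Big)^{1/2}\lesssim\sqrt{\mathcal A\mathcal Q}+\mathcal A .\end{aligned}$$
In particular $S\varphi\in L^1$, so (D2) extends (3.6) to this $\varphi$. Therefore
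$$\begin{aligned}\int\tilde v^{\,p-1}A_0\nabla\tilde v\cdot\nabla g&=(1-p)\int g\,\tilde v^{\,p-2}A_0\nabla\tilde v\cdot\nabla\tilde v+\int A_0\nabla\tilde v\cdot\nabla\varphi\\&\ge\frac{1-p}{\Lambda}\mathcal Q-C\sqrt{\mathcal A\mathcal Q}-C\mathcal A\ \ge\ -\frac{C_2}{1-p}\,\mathcal A .\qquad∎\end{aligned}$$

## 4. Proof of Theorem 1.1

We first record the case $p=0$. Let $v$ be as in Proposition 3.1, with $v-f\in\mathcal D$ for some $f\in\mathcal F_+$. By (D1), $\log\tilde v-H_0(\log f)\in\mathcal D$. Test the equation of $g_0$ with this function. If $\int Vg_0<\infty$, then (3.1) gives
$$\langle\log\tilde v-H_0(\log f)\rangle_{I_0}=\int\tilde v^{-1}A_0\nabla\tilde v\cdot\nabla g_0\ge-C_2\int Vg_0 .$$

For $X\in I_0$, the weak Harnack inequality for $G_0V_n$ and (2.4) give $\int Vg_0\lesssim G_0V(X)$. Also $\tilde v\approx v(X)$ on $I_0$. Hence
$$\langle H_0(\log f)\rangle_{I_0}\le\log v(X)+C(1+G_0V(X)),\qquad X\in I_0.\tag{4.1}$$

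### Proof of (a)

Let $X\in I_0$ and $\bar\omega=|I_0|^{-1}\int_{I_0}\omega_0^Y\,dY$. With $v=H_1f$, inequality (4.1) reads
$$\int\log f\,d\bar\omega-\log\int f\,d\omega_1^X\le C(1+G_0V(X)).$$
By density this holds for all positive continuous $f$.

The Donsker–Varadhan formula [DE, §1.4] says that the supremum of the left side equals $\int\log(d\bar\omega/d\omega_1^X)\,d\bar\omega$ if $\bar\omega\ll\omega_1^X$, and is infinite otherwise. So $\bar\omega\ll\omega_1^X$, and this entropy is at most $C(1+G_0V(X))$. Replacing $\log$ by $\log^+$ increases it by at most $1/e$. Harnack's inequality gives $\omega_0^X\le C\bar\omega$, and (a) follows.

### Proof of (b)

Let $K_n=\sup G_1V_n<\infty$ and $v=1+K_n-G_1V_n$. Then $v\ge1$ and $|L_1v|=V_n\le Vv$. Apply (4.1) with the constant $f=1+K_n$, at a point $X$ where $v(X)\le2$. This gives $\log(1+K_n)\le C(1+M_0)$. Letting $n\to\infty$,
$$M_1\le e^{C(1+M_0)}.\tag{4.2}$$
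This proves (b) when $C_1M\ge1$.

If $C_1M<1$, the numbers $a_I/\sqrt{C_1M}$ lie in $[\alpha(I),1]$ by (2.3). Applying (4.2) to them gives $M_1/(C_1M)\le e^{C(1+1/C_1)}$. So $M_1\lesssim M$.

### Proof of (c)

We prove (1.2) first. Given $s>1$ with conjugate exponent $s'$, set
$$p=\frac{2(s-1)}{2s-1}\in(0,1),\qquad \gamma=2-p\in(1,2),\qquad \kappa=\frac{C_2\,p}{1-p}=2C_2(s-1).$$
Then $p/\gamma=1/s'$ and $\gamma-1=1/(2s-1)$. If $s(s-1)M$ is small enough, then
$$\kappa M\le c_1,\qquad\kappa\le\frac{\gamma-1}{2M}.\tag{4.3}$$

Fix $I_0$ and $n$, and let $g$ be given by Lemma 2.1 with this $\kappa$. Let $f\in\mathcal F_+$, $v=H_1f$ and $w=\tilde v^{\,p}$. Multiplying (3.1) by $p$ gives
$$\int A_0\nabla w\cdot\nabla g\ge-\kappa\int Vwg.\tag{4.4}$$

We compare $w$ with an explicit subsolution of $L_0+\kappa V_n$. Put
$$U=H_0(f^{1/s'}),\qquad T=1+\frac{G_0V_n}{M}\in[1,2],\qquad Z=U^\gamma T^{1-\gamma}.$$
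The function $\Theta(x,y)=x^\gamma y^{1-\gamma}$ is convex on $(0,\infty)^2$. By (D1), $\Theta_x(U,T)g$ and $\Theta_y(U,T)g$ lie in $\mathcal D$. Convexity, the equations $L_0U=0$ and $L_0T=V_n/M$, and (4.3) give
$$\begin{aligned}\int A_0\nabla Z\cdot\nabla g&\le\int A_0\nabla U\cdot\nabla(\Theta_xg)+\int A_0\nabla T\cdot\nabla(\Theta_yg)\\&=-\frac{\gamma-1}{M}\int\frac{V_nZg}{T}\le-\kappa\int V_nZg.\end{aligned}\tag{4.5}$$

By (D1), both $w-f^p$ and $Z-f^p$ lie in $\mathcal D$. Test the equation of $g$ with $w-Z$, and use (4.4) and (4.5):
$$\langle w-Z\rangle_{I_0}=\int A_0\nabla(w-Z)\cdot\nabla g+\kappa\int V_n(w-Z)g\ \ge\ -\kappa\|w\|_\infty\int(V-V_n)g_0 .$$
The right side tends to $0$ as $n\to\infty$, by (2.4). Since $Z\ge U^\gamma/2$, we obtain $\langle U^\gamma\rangle_{I_0}\le2\langle w\rangle_{I_0}$.

Harnack's inequality now gives $U^\gamma\lesssim v^p$ on $I_0$, and $I_0$ was arbitrary. With $f=\varphi^{s'}$ this says
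$$\int\varphi\,d\omega_0^X\le C\Big(\int\varphi^{s'}d\omega_1^X\Big)^{1/s'}\qquad(\varphi\in\mathcal F_+,\ X\in\Omega).$$
By density and duality, $\omega_0^X\ll\omega_1^X$ and (1.2) holds.

Finally, the definition of $\alpha$ is symmetric in the two operators. By (b) we may exchange them and replace $M$ by $M'=CMe^{CM}$. This gives $\omega_1^X\ll\omega_0^X$, with the $L^q$ bound whenever $q(q-1)M'$ is small enough. The exponent in (1.1) meets this requirement if the constant there is large. ∎

## 5. Bounds for $\alpha$

**Proposition 5.1.** There are $r=r(d,\Lambda)<\infty$ and $\beta=\beta(d,\Lambda)>0$ such that the following hold.

**(i)** $\alpha(I)\lesssim\langle|A_1-A_0|^r\rangle_{5I}^{1/r}\le\inf_I\varrho$.

**(ii)** If $\ell(I)|\nabla A_k|\le K$ on $8I$ for $k=0$ or $k=1$, then (i) holds with $r=2$ and a constant depending also on $K$.

**(iii)** Let $A_1=b(A_0+E+\mathcal T)$, where $\Lambda^{-1}\le b\le\Lambda$ is scalar and $\mathcal T$ is bounded and antisymmetric. Then
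$$\alpha(I)\lesssim\|E\|_{L^\infty(5I)}+\ell(I)\big\langle|\nabla b|^2+|\operatorname{div}\mathcal T|^2\big\rangle_{5I}^{1/2}.$$

**(iv)** Suppose that on each $J\sim I$, the matrix $A_1$ is the restriction of a $\Lambda$-elliptic field that is $\varepsilon_J\ell(J)\mathbb Z^d$-periodic, and $A_0$ is its homogenized matrix. If all $\varepsilon_J\le\varepsilon\le1$, then $\alpha(I)\lesssim\varepsilon^\beta$.

*Proof.* Scale so that $\ell(I)=1$, and fix a smooth domain $D$ with $4I\subset D\subset5I$. Let $L_iu=0$ in $8I$ with $\operatorname{osc}u=1$. Let $h$ solve $L_jh=0$ in $D$ with $h-u\in W_0^{1,2}(D)$. Meyers' interior and global estimates [Me] give $p_0>2$ with
$$\|\nabla u\|_{L^{p_0}(D)}+\|\nabla h\|_{L^{p_0}(D)}\lesssim1.$$
Let $z\in W_0^{1,2}(D)$ solve $L_j^\top z=\operatorname{sgn}(u-h)$. Then $\|z\|_\infty+\|\nabla z\|_2\lesssim1$, and
$$\int_D|u-h|=\int_DA_j\nabla u\cdot\nabla z=\int_D(A_j-A_i)\nabla u\cdot\nabla z.\tag{5.1}$$

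Hölder's inequality gives (i). In case (ii), one of $\nabla u,\nabla z$ is bounded in $D$ and the other is in $L^2$.

For (iii), call the right side $\eta$. We may assume $\eta\le1$. Let $\zeta\in W_0^{1,2}(D)$ satisfy $\|\zeta\|_\infty+\|\nabla\zeta\|_2\lesssim1$. Then
$$A_1\nabla u\cdot\nabla\zeta-A_0\nabla u\cdot\nabla(b\zeta)=(E+\mathcal T)\nabla u\cdot\nabla(b\zeta)-\zeta b^{-1}A_1\nabla u\cdot\nabla b .$$
By antisymmetry, $|\int\mathcal T\nabla u\cdot\nabla(b\zeta)|=|\int b\zeta\operatorname{div}\mathcal T\cdot\nabla u|$. So the integral of the right side is $O(\eta)$. Take $\zeta=z$ if $i=0$ and $\zeta=z/b$ if $i=1$, and use the first equality in (5.1).

For (iv) we use the standard localized two-scale expansion, as in [DGMQ]. Rename $u,h$ as $u_0,u_1$ so that $L_ku_k=0$. On each $J$, take the correctors $\phi_k$ and the antisymmetric flux correctors $\sigma_k$ [JKO, Ch. 1]. They satisfy
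$$A_1(\mathbf e_k+\nabla\phi_k)=A_0\mathbf e_k+\operatorname{div}\sigma_k,\qquad \|\phi_k\|_{L^2(J)}+\|\sigma_k\|_{L^2(J)}\lesssim\varepsilon .$$

Let $\tau=\varepsilon^{1/3}$. Let $\eta$ be a cutoff that vanishes within distance $\tau$ of $\partial D\cup\bigcup_J\partial J$, equals $1$ beyond distance $2\tau$, and has $|\nabla\eta|\lesssim1/\tau$. Put $\xi_k=\eta\,\partial_ku_0$. Since $A_0$ is constant on each $J$, we have $|\xi_k|\lesssim\tau^{-1}$ and $|\nabla\xi_k|\lesssim\tau^{-2}$.

For $\hat u=u_0+\sum_k\phi_k\xi_k$, a direct computation gives
$$A_1\nabla\hat u=A_0\nabla u_0+\sum_k\operatorname{div}(\xi_k\sigma_k)+R,$$
$$R=(1-\eta)(A_1-A_0)\nabla u_0+\sum_k(\phi_kA_1-\sigma_k)\nabla\xi_k .$$
The first two terms of $A_1\nabla\hat u$ are divergence free. Hence $\hat u-u_1\in W_0^{1,2}(D)$ solves $L_1(\hat u-u_1)=-\operatorname{div}R$, and
$$\|u_0-u_1\|_2\lesssim\varepsilon\tau^{-1}+\|R\|_2\lesssim\tau^{1/2-1/p_0}+\varepsilon\tau^{-2}\lesssim\varepsilon^\beta.\qquad∎$$

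## 6. From Carleson conditions to $M_0$

In this section $\Omega$ satisfies the CDC: $\operatorname{Cap}(\overline{B(x,R)}\setminus\Omega)\gtrsim R^{d-2}$ for $x\in\partial\Omega$ and $0<R<R_0:=\operatorname{diam}\partial\Omega$. Constants may depend on the geometric constants in the hypotheses. We also assume
$$\alpha(I)=0\quad\text{whenever }\operatorname{dist}(I,\partial\Omega)>R_0.\tag{6.1}$$
This is vacuous if $\Omega$ is bounded or $\partial\Omega$ is unbounded.

We use two standard consequences of the CDC [HKM, Chs. 6 and 11]. Let $x\in\partial\Omega$ and $R\le10R_0$.

* **(C1)** If $0\le u\in\mathcal D$ is bounded and $L_0u=0$ in $\Omega\cap B(x,R)$, then $u(Y)\lesssim(|Y-x|/R)^\theta\sup u$, for some fixed $\theta>0$.
* **(C2)** $\omega_0^Y(B(x,2R))\gtrsim1$ for $Y\in\Omega\cap B(x,R)$.

### 6.1. Localization

**Lemma 6.1.** There is $K$ such that
$$M_0\lesssim\sup_{\delta(X)\le2R_0}\ \sum_{I\subset B(X,K\delta(X))}\alpha(I)^2\,\omega_0^X(\Delta_I).$$

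*Proof.* If $\alpha(I)\ne0$, then
$$\ell(I)^{-2}G_0\mathbf 1_I(X)\lesssim\omega_0^X(\Delta_I).\tag{6.2}$$
This holds on $\bar I$ by (2.1) and (C2), and then in $\Omega$ by the maximum principle.

The function $F=G_0V_n$ is bounded. If it is not zero, it attains its maximum at some $X\in\operatorname{supp}V_n$, and then $\delta(X)\le2R_0$. Let $x$ be a nearest boundary point to $X$.

Split $V_n=V'+V''$, where $V'$ collects the cubes contained in $B(X,K\delta(X))$. For $K\ge4$, the remaining cubes miss $B(x,R)$ with $R=K\delta(X)/4$. If $V''\ne0$, then $R\le2R_0$ by (6.1). So (C1) gives
$$G_0V''(X)\le CK^{-\theta}F(X)\le F(X)/2$$
for large $K$. Hence $\sup F\le2G_0V'(X)$. Apply (6.2) and let $n\to\infty$. ∎

Corollary 1.4 follows at once, since the sets $\Delta_I$ with a given $\ell(I)$ have bounded overlap.

### 6.2. Proof of Corollary 1.3

Ahlfors regularity implies the CDC. Fix $X\in\Omega$. For any $u$, we have $|u(X)|\le Nu$ on $\partial\Omega\cap B(X,2\delta(X))$, a set of measure $\gtrsim\delta(X)^{d-1}$. So $(D_p)$ and duality show that $\omega_0^X=k\sigma$ on $\partial\Omega$, with
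$$\|k\|_{L^{p'}(\sigma)}\lesssim\delta(X)^{-(d-1)/p}.$$

For $\lambda>0$, let $\mathcal I_\lambda$ be the family of cubes $I\subset B(X,K\delta(X))$ with $\omega_0^X(\Delta_I)>\lambda\sigma(\Delta_I)$. Apply Vitali's covering lemma to their balls $B(x_I,5\delta(x_I))$. Since $\sigma(\Delta_I)\approx\ell(I)^{d-1}$, we get
$$\sum_{I\in\mathcal I_\lambda}\alpha(I)^2\sigma(\Delta_I)\lesssim m\,\sigma\big(\{\mathcal Mk>c\lambda\}\cap B(X,C\delta(X))\big),$$
where $\mathcal M$ is the Hardy–Littlewood maximal operator of $\sigma$. Integrating in $\lambda$,
$$\sum_{I\subset B(X,K\delta(X))}\alpha(I)^2\omega_0^X(\Delta_I)\lesssim m\int_{B(X,C\delta(X))}\mathcal Mk\,d\sigma\lesssim m\,\delta(X)^{(d-1)/p}\|k\|_{p'}\lesssim m .$$
Lemma 6.1 gives $M_0\lesssim m$.

By (1.1) and Hölder's inequality, with $t=1+C'\sqrt m\,e^{C'm}\ge q'$,
$$\Big|\int f\,d\omega_1^X\Big|\le C\Big(\int|f|^{t}d\omega_0^X\Big)^{1/t}\qquad(X\in\Omega).$$
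Applying $(D_p)$ for $L_0$ to $|f|^t$ gives $(D_{pt})$ for $L_1$. ∎

### 6.3. The theorem of Akman, Hofmann, Martell and Toro

Let $\Omega$ be a 1-sided NTA domain with the CDC. We use the standard estimates collected in [AHMT, §2]: doubling, comparison of $G$ with $\omega$, change of pole, and local comparability of the elliptic measures of two operators that agree near a surface ball.

The norm $|||\varrho|||$ does not see the coefficients far from the boundary. So we first replace $A_1$ by $A_0$ on $\{\delta>cR_0\}$, with $c$ small. This does not increase $\varrho$, and it ensures (6.1).

Fix $X$ with $\delta(X)\le2R_0$. Each cube $I\subset B(X,K\delta(X))$ with $\alpha(I)\ne0$ lies in one of boundedly many balls $B'$ centred on $\partial\Omega$, of radius
$$r'=4\min\{2cR_0,\,(K+1)\delta(X)\}\approx\delta(X).$$
The pair $B=(8/c_0)B'$, $B'$ is admissible in the definition of $|||\varrho|||$. For $I\subset B'$,
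$$\omega_0^X(\Delta_I)\approx\omega_0^{X_B}(\Delta_I)\approx\int_I\frac{G_0(X_B,Y)}{\delta(Y)^2}\,dY .$$
Proposition 5.1(i) and Lemma 6.1 give $M_0\lesssim|||\varrho|||$. So (1.1) holds for the modified operator.

For every boundary ball $B$, undoing the modification changes $\omega_1^{X_B}$ on $B$ by a bounded factor. For small $B$ this is local comparability. For large $B$ it follows by a covering and Harnack's inequality. Thus, for the original operator,
$$\int_B\Big(\frac{d\omega_1^{X_B}}{d\omega_0^{X_B}}\Big)^q d\omega_0^{X_B}\le C^q .$$
If $B\subset B_0$, then $\omega_i^{X_B}\approx\omega_i^{X_{B_0}}/\omega_i^{X_{B_0}}(B)$ on $B$. This turns the last bound into $\omega_1\in RH_q(\omega_0)$.

We recover both parts of the main theorem of [AHMT], with $q$ given by (1.1) for $M\approx|||\varrho|||$. In particular, $|||\varrho|||\le c\,q^{-2}$ suffices for $RH_q$.

## 7. Proof of Theorem 1.2

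As in [CFK], we pull back the Laplacian by a quasiconformal map $\Psi$ of the half-plane $\mathbb H=\{(x,t):t>0\}$ onto itself, with increasing boundary values $\Phi:\mathbb R\to\mathbb R$. Put
$$\mathsf A=(\det D\Psi)(D\Psi^\top D\Psi)^{-1},\qquad A_1=\mathsf A\oplus\mathrm{Id}\quad\text{on }\Omega=\mathbb H\times\mathbb R^{d-2}.$$

If $u$ is harmonic in $\mathbb H$, then $u\circ\Psi$ is an $L_1$-solution. Bounded solutions in a half-space are determined by their continuous boundary data. So the marginals of $\omega_0^X$ and $\omega_1^X$ in the variable $x$ are comparable on $[0,1]$ to $dx$ and $d\Phi$ respectively.

By Jensen's inequality, it suffices to arrange that $d\Phi$ has no $L^q$ density on $[0,1]$. By Corollary 1.3, $M_0\lesssim\|\alpha\|_{\mathcal C}$.

**Bounded $M$.** For $0<\epsilon\le1$ let
$$\Psi(re^{i\theta})=r^\lambda e^{i\lambda\vartheta(\theta)},\qquad \vartheta(0)=0,\quad \vartheta'=1+\epsilon\mathbf 1_{(\pi/4,3\pi/4)},\quad \lambda=\frac2{2+\epsilon}.$$
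In the polar frame, $\mathsf A=\operatorname{diag}(\vartheta',1/\vartheta')$. Hence $|\mathsf A-\mathrm{Id}|\le\epsilon\mathbf 1_{\{|x|<t\}}$ and $\|\alpha\|_{\mathcal C}\lesssim\epsilon^2$.

On the other hand, $\Phi'(x)=\lambda x^{\lambda-1}$ is not in $L^q(0,1)$ for $q\ge1+2/\epsilon$. Taking $\epsilon=\min(1,c\sqrt M)$ proves the theorem for $M$ in any bounded range.

**Large $M$.** We use a stopped version of Kahane's measure [Kah]. To *split* a 4-adic interval means to multiply the density on its four quarters by $1,\frac32,\frac12,1$.

Fix a large integer $N$. A *round* on $J$ splits $J$ and its descendants through $N$ generations. Call one of the resulting $4^N$ intervals *good* if its density is at least twice that of $J$.

Start from Lebesgue measure on $\mathbb R$. Perform a round on $[0,1)$, then on each good interval, and so on. Let $\mu$ be the limit measure and $\mathcal S$ the family of split intervals. We need three facts.

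1. *The measure $\mu$ is doubling, uniformly in $N$.* The extreme quarters keep their density, so adjacent 4-adic intervals of equal length have masses within a factor $3$. Each quarter has at least $1/8$ of its parent's mass.

2. *For every 4-adic interval $K$, $\sum_{J\in\mathcal S,\,J\subset K}|J|\le3N|K|$.* Indeed, the good intervals of a round on $J$ have total length at most $|J|/2$.

3. *The good intervals of a round on $J$ have mass at least $(1-\sqrt2\rho^N)\mu(J)$,* where $\rho=\frac14(2+\sqrt{3/2}+\sqrt{1/2})<1$. Indeed, if $W$ is the product of the $N$ factors, then $\langle W\mathbf 1_{W<2}\rangle_J\le\sqrt2\,\langle\sqrt W\rangle_J=\sqrt2\rho^N$.

Suppose $\mu$ has a density $w$. Jensen's inequality on the good intervals of the $n$-th round gives
$$\int_0^1w^q\ge\big[(1-\sqrt2\rho^N)\,2^{q-1}\big]^n .$$
This tends to infinity with $n$ if $q\ge1+3\rho^N$ and $N$ is large.

Let $\Phi(x)=\int_0^xd\mu$, and take the Beurling–Ahlfors extension
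$$\Psi(x,t)=\Big(\frac1{2t}\int_{x-t}^{x+t}\Phi,\ \ \frac1t\int_x^{x+t}\Phi-\frac1t\int_{x-t}^x\Phi\Big).$$
By fact 1 and [BA], it is quasiconformal with an absolute constant.

If $\Phi$ is affine on $(x-2t,x+2t)$, then $\Psi$ is a similarity near $(x,t)$ and $\mathsf A(x,t)=\mathrm{Id}$. Otherwise this interval contains one of the three interior division points of some $J\in\mathcal S$. Passing to an ancestor of $J$ when $|J|<t\le1$, we see that $\{\mathsf A\ne\mathrm{Id}\}$ is covered by $\{|x|\le3t\}$ and the truncated cones
$$\{|x-z|\le6t\le6|J|\},\qquad J\in\mathcal S,\quad z\text{ a division point of }J .$$
The cubes with $\alpha(I)\neq0$ project into fixed enlargements of these cones.

Consider the $dx\,dt/t$ measure of the union of the enlarged cones within a Carleson box of size $R$. Each cone with $|J|\le R$ contributes $O(|J|)$, and by fact 2 those meeting the box contribute $O(NR)$ in total. The other cones meeting the box have boundedly many distinct vertices, since these vertices are $R/4$-separated. They contribute $O(R)$.

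Hence $M_0\lesssim\|\alpha\|_{\mathcal C}\lesssim N$. Taking $N=\lfloor cM\rfloor$ completes the proof. ∎
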